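# Exact intermittency for diffusion in a critical incompressible random drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffusion in the curl of the planar Gaussian free field and its analogues in higher dimensions. At every Péclet number, the Jacobian of the harmonic coordinates is almost surely asymptotic to an explicit Brownian motion on $SL(d)$, up to one random invertible matrix. We determine all its positive moments up to constants. We prove the moment exponent for the Lagrangian coordinates conjectured by Morfe, Otto and Wagner. We also find the growth rates of the entire harmonic coordinates, one of which is sublinear.

## 1. Introduction

### The model

Fix $d\ge2$ and a Péclet number $\varepsilon>0$. Let $k_L$ be a stationary centered Gaussian field of skew matrices on $\mathbb R^d$. Its entries above the diagonal are independent, with spectral density proportional to $|\xi|^{-d}\mathbf 1\{1/L<|\xi|\le1\}$ and variance $\frac{d\varepsilon^2}{2(d-1)}\ln L$. All the $k_L$ are built from one white noise. Put $b_L=\operatorname{div}k_L$ and $b=\lim b_L$, and consider
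$$dX_t=b(X_t)\,dt+\sqrt2\,dW_t .$$
This is the ensemble of [OW] for $d=2$ and of [MOW] for all $d$.

Let $a_L=I+k_L$. The *harmonic coordinates* are the row vector $u_L$ solving $\operatorname{div}(a_L\nabla u_L)=0$ whose Jacobian $F_L=(\partial_iu_L^l)_{il}$ is stationary with mean $I$. By qualitative homogenization [Oe], they exist, $u_L-x$ is sublinear, and
$$\mathbb E[a_LF_L]=\mathbb E[F_L^TF_L]=\lambda_LI .$$

Set $\tilde\lambda_L=(1+\varepsilon^2\ln_+L)^{1/2}$. The matrix $\nabla(-\Delta)^{-1}b_L(0)$ is a Brownian motion in $\ln L$. Otto and Wagner introduced the $SL(d)$-valued Itô exponential
$$dG_L=\tilde\lambda_L^{-1}\,G_L\,d\big(\nabla(-\Delta)^{-1}b_L(0)\big),\qquad G_1=I,$$
as a model for $F_L(0)$.

### Previous results

The $t\sqrt{\ln t}$ superdiffusivity was established with increasing precision in [TV, CHT, CMOW, ABK]. For fields with a finite-range decomposition, Armstrong, Bou-Rabee and Kuusi [ABK] proved a quenched invariance principle at every Péclet number. They also proved Liouville theorems, and showed that entire harmonic coordinates are nearly affine at every large scale.

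The known results on intermittency require $\varepsilon\ll1$.

- Otto and Wagner [OW] showed, for $d=2$, that $|F_L|^2/\mathbb E|F_L|^2$ is not equi-integrable, and that $\mathbb E|\det F_L|\lesssim1+\varepsilon\lambda_L$. They computed the fourth moment only for a proxy.
- Morfe, Otto and Wagner [MOW] approximated the gradient of the expected particle position by $G_L$ in $L^2$. Their relative error bound is $O(\varepsilon)$ and does not vanish as $L\to\infty$. They proved (1.1) below with exponent $1+\frac{d+4}{d+2}(p-1)$, when $\varepsilon^2\tilde\lambda_{|x|}\ll1$. They conjectured, after their Theorem 2, that the exponent can be raised to that of $G_L$.
- Kuzgun, Otto and Wagner [KOW] found the growth of the even moments of $G_L$ in all dimensions. They note that they cannot transfer this information to the diffusion.

### New results

Define
$$\zeta(q)=\frac{q(q+d)}{2(d+2)},\qquad \chi_i=\frac{d(d+1-2i)}{4(d-1)(d+2)}\quad(1\le i\le d).$$
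The following theorems hold **for every $d\ge2$ and every $\varepsilon>0$**. Constants may depend on $d$, $\varepsilon$ and the moment exponent.

**Theorem 1 (all moments).** For every $q>0$, uniformly in $L\ge1$,
$$\mathbb E|F_L|^q\asymp\tilde\lambda_L^{\zeta(q)},\qquad \mathbb E|\det F_L|^q\asymp1 .$$

**Theorem 2 (pathwise asymptotics).** There is a random matrix $Z\in GL(d)$ such that, along $L=2^m$,
$$F_L(0)\,G_L^{-1}\to Z\quad\text{almost surely.}$$
Along this sequence, the $i$-th singular value of $F_L(0)$ is almost surely $(\ln L)^{\chi_i+o(1)}$. With $\tau=\ln\tilde\lambda_L$,
$$\sqrt{\tfrac{d+2}{\tau}}\,\Big(\ln|F_L(0)|-\tfrac{d}{2(d+2)}\,\tau\Big)\Rightarrow\mathcal N(0,1).$$

Let $\mathbf u(t,x)$ be the expectation of $X_t$ over $W$, given $X_0=x$. For $x\ne0$ write $\ell_x(w)=(w(x)-w(0))/|x|$.

**Theorem 3 (the Morfe–Otto–Wagner conjecture).** For all $p\ge1$, $T>0$ and $x\neq0$,
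$$\mathbb E\Big(\frac1T\int_0^T|\ell_x(\mathbf u(t))|^2dt\Big)^p\ge c\max\{1,\tilde\lambda_{\sqrt T}/\tilde\lambda_{|x|}\}^{\zeta(2p)}.\tag{1.1}$$
The exponent is exact for smooth time averages. Fix a probability density $\theta\in C_c^\infty(0,1)$ and put $\mathbf u_T=\int\theta(s)\mathbf u(sT)\,ds$. For $q>0$, large $T$ and $0<|x|\le T^{1/4}$,
$$\mathbb E|\ell_x(\mathbf u_T)|^q\asymp(\tilde\lambda_{\sqrt T}/\tilde\lambda_{|x|})^{\zeta(q)}.\tag{1.2}$$

Write $(f)_Q$ for the average of $f$ over $Q$, and $\|f\|_Q=(|f|^2)_Q^{1/2}$.

**Theorem 4 (entire solutions).** Almost surely, the solutions of $\Delta v+b\cdot\nabla v=0$ on $\mathbb R^d$ with $\|v\|_{B_R}=O(R^{5/4})$ have a basis $1,v^1,\dots,v^d$ such that
$$\|v^i-(v^i)_{B_R}\|_{B_R}=R(\ln R)^{\chi_i+o(1)} .$$

For $d=2$ the exponents are $\pm\frac18$. In every dimension, $v^d$ is nonconstant and sublinear, so the large-scale Lipschitz estimate fails.

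### Method

The main new step, in Section 5, is an expansion of the true harmonic coordinates when one frequency shell is added. Near the origin they are multiplied by a matrix. This matrix is the Euler step for $G_L$, plus a small martingale difference, plus an absolutely summable error. Exceptional events must be rare enough not to affect any moment.

Sections 2–4 prove the required homogenization estimates for the present ensemble. Lemma 1 adapts the proxies of [CMOW]. Section 3 uses the coarse-grained matrices and the contraction idea of [AK], first applied to critical drifts in [ABK]. Lemma 6 is an excess-decay iteration in the style of [AL].

## 2. Conventions and the order of $\lambda_L$

We take $L=2^m$ and from now on write $a_m,u_m,F_m,\lambda_m,G_m,b_m$. Then $a_m=I+j_1+\dots+j_m$, where the independent shells $j_n$ carry the frequencies $2^{-n}<|\xi|\le2^{1-n}$. Let $\mathcal F_m=\sigma(j_1,\dots,j_m)$. For other values of $L$, shift the dyadic grid and make the first shell thinner. All estimates are uniform under this change.

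Let $\square_n$ be the centered cube of side $2^n$. The norm $\|\cdot\|_{L^q}$ refers to the probability space. Relative to the current scale index $n$:

- "poly" denotes a bound $Cn^C$;
- $\mathfrak n$ denotes a *negligible* error, bounded by $C_Kn^{-K}$ for every $K$;
- an event is *overwhelming* if it fails with probability at most $Ce^{-n^2}$.

Put $g(n)=\lceil\ln^2n\rceil$ and $h(n)=\lceil\ln^5n\rceil$. Then $2^{-cg}$ is negligible and $g^2=o(h)$.

A *solution for $a$* solves $\operatorname{div}(a\nabla u)=0$. Adding a constant skew matrix to $a$ does not change the solutions. If $|a|\le M$ on a cube $Q$ of side $\rho$, Caccioppoli's inequality gives $\|\nabla u\|_{3Q/4}\le CM\rho^{-1}\|u-(u)_Q\|_Q$.

Let $\psi_n=(-\Delta)^{-1}\operatorname{div}j_n$, $\Gamma_n=\nabla\psi_n$, and
$$Y_{n,N}=1+\sup_{\square_{\max(n,N)}}\big(2^{-n}|\psi_n|+|j_n|+|\Gamma_n|+2^n|\nabla j_n|+2^n|\nabla\Gamma_n|\big).$$
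Scaling and a union bound show that
$$Y_{n,N}\text{ has subgaussian norm at most }C(1+(N-n)_+)^{1/2}.\tag{2.1}$$

Put $\gamma=\frac12\varepsilon^2\ln2$ and $\Gamma=\Gamma_n(0)$. By Fourier transform, $\mathbb E\Gamma_{il}\Gamma_{i'l'}$ is the average of $\frac{\gamma d}{d-1}\xi_i\xi_{i'}(\delta_{ll'}-\xi_l\xi_{l'})$ over the unit sphere. Hence, for unit vectors $y$,
$$\operatorname{tr}\Gamma=0,\quad\mathbb E\Gamma^2=0,\quad\mathbb E\Gamma\Gamma^T=\mathbb E\Gamma^T\Gamma=\gamma I,\quad\mathbb E(y\cdot\Gamma y)^2=\frac\gamma{d+2}.\tag{2.2}$$
Integration by parts gives $\mathbb E j_n\Gamma_n=\gamma I$.

**Lemma 1.** $\lambda_m\asymp\sqrt m$.

*Proof.* Let $\Lambda_0=1$ and $\Lambda_{m+1}=\Lambda_m+\gamma/\Lambda_m$, so that $\Lambda_m\asymp\sqrt m$. For a skew field $\sigma$, let $\partial\sigma$ be the divergence-free field $(\sum_l\partial_l\sigma_{il})_i$. We construct stationary fields, all zero at $m=0$, with
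$$a_m(e_i+\nabla\phi^i)=\Lambda_me_i+\partial\sigma^i+f^i .\tag{2.3}$$
Write $a=a_m$, $\Lambda=\Lambda_m$, $j=j_{m+1}$, $\psi=\psi_{m+1}$ and $V^i=x_i+\psi^i/\Lambda$. With summation over $l$, the product rule shows that the following fields satisfy (2.3) at step $m+1$:
$$\phi_+^i=\psi^i/\Lambda+\phi^l\partial_lV^i,\qquad\sigma_+^i=\tau^i+(\sigma^l+\phi^lj)\partial_lV^i,\qquad f_+^i=f^l\partial_lV^i+N^i,$$
$$N^i=(\phi^la-\sigma^l)\nabla\partial_lV^i+(j\nabla\psi^i-\gamma e_i)/\Lambda-\phi^l\partial_lV^i\,\partial j .$$
Here $\tau^i$ is a skew potential of the band-limited divergence-free field $\nabla\psi^i+je_i$, and has size $2^m$.

Independence and the triangle inequality give $\|\phi\|_{L^4}\le C2^m/\Lambda$ and $\|\sigma\|_{L^2}\le C2^m$. Since $\|a\|_{L^4}\le C\Lambda$, we get $\|N\|_{L^2}\le C/\Lambda$. Also $\mathbb E[N|\mathcal F_m]=0$, because $\partial j$ and $\nabla\psi$ are uncorrelated at a point by parity. By (2.2), $x_m=\mathbb E|f|^2/\Lambda_m$ therefore satisfies
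$$x_{m+1}\le x_m+C\Lambda_m^{-5/2}(1+x_m).$$
Thus $x_m$ is bounded. Testing (2.3) with the gradient of the harmonic coordinates for $a_m^T$ gives $|\lambda_m-\Lambda_m|\le C(\lambda_m\Lambda_m)^{1/2}$. ∎

## 3. Coarse-graining

Let $a=I+k$ with $k$ skew and $|a|\le M$ on a cube $Q$. For $P=(p_1,p_2)\in\mathbb R^{2d}$, define the symmetric matrix $A(Q;a)$ by
$$P\cdot A(Q;a)P=\min\big(\|\nabla w\|_Q^2+\|\sigma-k\nabla w\|_Q^2\big).$$
The minimum is over $w\in p_1\cdot x+H^1_0(Q)$ and vector fields $\sigma$ with $\sigma-p_2\perp\nabla H^1(Q)$. Put
$$J(Q,P;a)=P\cdot AP+2p_1\cdot p_2=\min\|\sigma+a^T\nabla w\|_Q^2 .$$
Thus $J^{1/2}$ is a seminorm in $P$. We use four properties.

**(A1)** Gluing competitors shows that $A$ and $J$ are subadditive. The constant competitor, which can also be used on any leftover set, gives $|A|\le CM^2$.

**(A2)** Adding a constant skew matrix $\kappa$ to $a$ amounts to replacing $P$ by $(p_1,p_2-\kappa p_1)$: substitute $\sigma-\kappa\nabla w$ for $\sigma$. For variable skew $\kappa$, we have $A(Q;a+\kappa)\le(1+\sup|\kappa|)^2A(Q;a)$. So $A$ is $CM^2$-Lipschitz in $a$ for the supremum norm.

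**(A3)** The Euler–Lagrange equations say that the minimizing field $\sigma+a^T\nabla w$ is the gradient of a solution $v=v(Q,P;a)$. For every solution $u$ in $Q$,
$$p_1\cdot(a\nabla u)_Q+p_2\cdot(\nabla u)_Q=(\nabla v\cdot\nabla u)_Q\le J(Q,P;a)^{1/2}\|\nabla u\|_Q.\tag{3.1}$$
Polarization gives $((a\nabla v)_Q,(\nabla v)_Q)=AP+(p_2,p_1)$.

**(A4)** By cubic symmetry and the symmetry $k\to-k$,
$$\mathbb EA(\square_n;a_m)=\operatorname{diag}\big(s^+(m,n)I,\ s^-(m,n)^{-1}I\big).$$
Apply (3.1) to $u_m$ with $p_1=0$ or $p_2=0$, and take expectations. Together with the constant competitor, this gives $1\le s^-\le\lambda_m\le s^+\le Cm$. Put $\Theta=(s^+/s^-)^{1/2}$.

Suppose $n+g(n)\le l\le m\le Cn$. The field $a_m-a_l$ is centered, independent of $a_l$, and has negligible oscillation on $\square_n$ in every $L^q$. So (A2) gives
$$s^+(m,n)\le s^+(l,n)+\frac{C(m-l)}{s^-(l,n)}+\mathfrak n,\qquad\frac1{s^-(m,n)}\le\frac1{s^-(l,n)}+\mathfrak n.\tag{3.2}$$

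We also need a div–curl estimate. Let $Q$ have side $\rho$, and let $\bar f(x)$ be the average of $f$ over the cube of side $r\ll\rho$ centered at $x$. Let $\eta$ be a standard cutoff, supported in $Q/2$ and equal to $1$ on $Q/4$. For a solution $u$ and $c=(u)_{3Q/4}$,
$$(\eta\nabla\bar u\cdot\overline{a\nabla u})_Q=-((\bar u-c)\nabla\eta\cdot\overline{a\nabla u})_Q=(\eta|\nabla u|^2)_Q+O(Mr/\rho)\|\nabla u\|_{3Q/4}^2.\tag{3.3}$$
Indeed, $(\eta|\nabla u|^2)_Q=-((u-c)\nabla\eta\cdot a\nabla u)_Q$. By Poincaré's inequality, $(u-c)\nabla\eta$ and $\overline{(\bar u-c)\nabla\eta}$ differ by $O(r/\rho)\|\nabla u\|_{3Q/4}$ in mean square.

**Lemma 2 (concentration).** Let $n,l\le N$ and $g=g(N)$. Partition $\square_N$ into cells of side $2^n$. The following event is overwhelming at scale $N$:

- $|a_l|\le N^3$ on $\square_N$;
- for each cube $B$ made of cells and of side at least $2^{\max(n,l)+g-1}$, the average of $A(\,\cdot\,;a_l)$ over the cells in $B$ is within $2^{-g/2}$ of its mean.

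*Proof.* The first claim follows from (2.1). Project $a_l-I$ pointwise onto the ball of radius $CN^3$. This changes the means negligibly and makes $A$ a $CN^6$-Lipschitz function of the field.

A unit Cameron–Martin shift $f_i$ of $j_i$ is band-limited and has $\int|f_i|^2\le C2^{id}$. Sobolev's inequality gives $\sum_Q\sup_Q|f_i|^2\le C$ over any grid of side at least $2^i$. By Cauchy–Schwarz, the average over $B$ is $CN^72^{-gd/2}$-Lipschitz in the Cameron–Martin norm. Apply Gaussian concentration and a union bound over the at most $2^{CN}$ cubes $B$. ∎

**Lemma 3 (contraction).** Let $N_*$ be large and $g=g(N_*)$. Let $n\ge N_*/2$ and $N=n+3g\le N_*$. Assume either

1. $l=m\le n$, or
2. $l=n+g$ and $m=N+g$.

Let $\mu=(s^+s^-)^{1/2}(l,n)$. Put $\Phi=0$ in case 1 and $\Phi=g^2/\mu$ in case 2. Then
$$\Theta(m,N)-1\le(1-c)(\Theta(l,n)-1)+C\Phi^2\Theta(l,n)+\mathfrak n .$$

*Proof.* Write $\Theta=\Theta(l,n)$, $\Theta'=\Theta(m,N)$ and $\kappa=a_m-a_l$. Since $\mu\ge\lambda_l^{1/2}$, we have $\Phi=o(1)$. Fix a unit vector $e$ and take $P=(\mu^{-1/2}e,-\mu^{1/2}e)$. A *block* is a cube of side $2^{n+2g}$ made of cells of side $2^n$.

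Let $v=v(\square_N,P;a_m)$, and let $V=\nabla v(Q,P;a_m)$ on each cell $Q$. By (3.1), the quantity $\mathcal D=\|\nabla v-V\|_{\square_N}^2$ equals the cell average of $J$ minus $J(\square_N)$. By (3.2) and the arithmetic–geometric mean inequality,
$$\mathbb E\mathcal D\le2(\Theta-\Theta')+C\Theta\Phi^2+\mathfrak n.\tag{3.4}$$
Choose a realization with $\mathcal D\le2\mathbb E\mathcal D$, in the event of Lemma 2, and with $|\kappa|+2^l|\nabla\kappa|\le g^2$ on $\square_N$. One exists by Markov's inequality and (2.1).

Let $\hat A$ be $A$ multiplied on both sides by $\operatorname{diag}(\mu^{-1/2},\mu^{1/2})$. Its block averages for $a_l$ are $\Theta I+\mathfrak n$. By (A2), those for $a_m$ are $\Theta I+O(\Theta\Phi)+\mathfrak n$. Thus (A3) gives, on each block $B$,
$$\big(\mu^{-1/2}(a_mV)_B,\ \mu^{1/2}(V)_B\big)=(\Theta-1)(e,-e)+O(\Theta\Phi)+\mathfrak n .$$
On each cell, $\nabla v-V$ is the gradient of a solution. By (3.1) and Cauchy–Schwarz, replacing $V$ by $\nabla v$ changes the left side by at most $C\Theta^{1/2}\|\nabla v-V\|_B$. Hence
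$$(\nabla v)_B\cdot(a_m\nabla v)_B\le-\tfrac12(\Theta-1)^2+C\Theta^2\Phi^2+C\Theta\|\nabla v-V\|_B^2+\mathfrak n.\tag{3.5}$$
The block average of $J(\,\cdot\,,P;a_l)$ is $2(\Theta-1)+\mathfrak n$. By (A2) and the triangle inequality for $J^{1/2}$,
$$\|V\|_B^2\ge\Theta-1-C\Theta\Phi^2-\mathfrak n.\tag{3.6}$$

Apply (3.3) on $\square_N$ with $r=2^{n+2g}$. Each averaging cube differs from a block by a volume fraction $O(2^{-g})$, so replacing it by that block costs $\mathfrak n$. Inserting (3.5) and (3.6) yields
$$\Theta(\Theta-1)=(\Theta-1)+(\Theta-1)^2\le C\Theta\mathcal D+C\Theta^2\Phi^2+\mathfrak n .$$
Divide by $\Theta$ and use (3.4). ∎

Iterate the lemma $g$ times, starting from $\Theta\le\text{poly}$. In case 2 this gives $\Theta(n+g,n)\le2$ for $n\ge0.6N_*$. Then $\mu\ge\lambda_l/2$, so $\Phi^2\le Cg^4/n$, and we iterate $g$ more times. For $0.7N_*\le n\le N_*$ we obtain
$$\Theta(n+g,n)-1\le Cg^4/n,\qquad\Theta(m,n)-1\le\mathfrak n\quad\text{if }m\le n-3g^2.\tag{3.7}$$

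Call $Q$ *$(\lambda,\delta)$-good for $a$* if, for all $p$,
$$J(Q,(p,-\lambda p);a)\le\delta^2\lambda|p|^2,\qquad J(Q,(0,p);a)\le4|p|^2/\lambda .$$
By (3.1), solutions in a good cube satisfy
$$|((a-\lambda)\nabla u)_Q|\le\delta\lambda^{1/2}\|\nabla u\|_Q,\qquad|(\nabla u)_Q|\le2\lambda^{-1/2}\|\nabla u\|_Q.\tag{3.8}$$

**Proposition 4.** (a) Let $n$ be large, $h=h(n)$ and $l=n-3h$. For a field $a=a_n+\sum_{i>n}t_i(j_i-j_i(0))$ with $|t_i|\le1$, put
$$X_n=\sum_{i>l}2^{-(i-n-3h)_+}Y_{i,n+3h},\qquad\delta_n=CX_n/\sqrt n,$$
where the sum includes only the shells present in $a$. There is an overwhelming event $\mathcal E_n\in\mathcal F_l$ on which the following holds for every such $a$ with $\delta_n\le1$. We have $|a|\le\text{poly}$ on $\square_{n+3h}$, and every cube of side $2^{n-2h}$ in $\square_{n+3h}$ is $(\lambda_n,\delta_n)$-good for $a$.

(b) Let $N$ be large, $g=g(N)$ and $m\le N-4g^2$. There is a deterministic negligible $\delta'_N\ge2^{-g/4}$ such that the following event is overwhelming at scale $N$. We have $|a_m|\le N^3$ on $\square_N$, and every cube of side $2^{N-g}$ in $\square_N$ is $(\lambda_m,\delta'_N)$-good for $a_m$.

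*Proof.* (a) Let $g=g(n)$. Take for $\mathcal E_n$ the event of Lemma 2 for $a_l$ on $\square_{n+3h}$, with cells of side $2^{l-g}$. By (3.7), (3.2) and (A4),
$$s^\pm(l,l-g)=\lambda_n(1+O(h/n)).$$
So on a cell, $J(\,\cdot\,;a_l)$ has mean at most $Ch\lambda_n|p|^2/n$ at $(p,-\lambda_np)$. Its mean at $(0,p)$ is at most $2|p|^2/\lambda_n$.

Up to a negligible volume fraction, a cube $Q$ of side $2^{l+h}$ is filled by a cube made of cells. The field $\kappa=a-a_l$ is bounded by $CX_n$ and has negligible oscillation on cells. By (A1), (A2), Lemma 2 and the triangle inequality,
$$J(Q,(p,-\lambda_np);a)^{1/2}\le C\big((h\lambda_n/n)^{1/2}+X_n\lambda_n^{-1/2}\big)|p| .$$
The substitution in (A2) does not change $(0,p)$. Since $X_n\ge h$, Lemma 1 finishes the proof.

(b) Argue in the same way with cells of side $2^{N-2g}$, with $\kappa=0$, and with the second bound in (3.7). ∎

## 4. Regularity

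For a given averaging scale $r$ and a given $\lambda$, put
$$\mathcal Cw=\lambda^{-1}\overline{a\nabla w}-\nabla\bar w,\qquad Sw=\lambda^{-1/2}\nabla w .$$
A solution satisfies $-\Delta\bar u=\operatorname{div}\mathcal Cu$.

**Lemma 5.** Let $Q$ have side $\rho$, with $|a|\le M$ on $Q$ and $1\le\lambda\le M$. Suppose all its subcubes of side $r$ are $(\lambda,\delta)$-good, where $CM^3r/\rho\le\delta^2\le1$. Every solution $u$ in $Q$ satisfies
$$\|\mathcal Cu\|_{Q/2}\le C\delta\|Su\|_Q,\qquad\|Su\|_{Q/4}\le C\|\nabla\bar u\|_{Q/2}+C\delta\|Su\|_Q.\tag{4.1}$$
Moreover, there is $v$ with $\Delta v=0$ on $Q/8$ and
$$\|u-v\|_{Q/8}\le C\delta\|u-(u)_Q\|_Q.\tag{4.2}$$

*Proof.* The first bound is (3.8), and the second then follows from (3.3).

Let $\omega=\rho^{-1}\|u-(u)_Q\|_Q$. Apply (3.3) with $\eta^2$ in place of $\eta$. By Caccioppoli's inequality, the error is at most $C\omega^2$. By (3.8), $|\overline{a\nabla u}|^2\le9\lambda\overline{|\nabla u|^2}$. Moving this average onto $\eta^2$ gives
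$$\|\eta\nabla u\|_Q^2\le C\lambda^{1/2}\omega(\|\eta\nabla u\|_Q+\omega).$$
Hence $\|Su\|_{Q/4}\le C\omega$. Let $v$ be harmonic with the boundary values of $\bar u$ on $Q/8$. Then $\|\nabla(\bar u-v)\|_{Q/8}\le\|\mathcal Cu\|_{Q/8}\le C\delta\omega$. Also $\|u-\bar u\|_{Q/8}\le CrM\omega$. ∎

Fix a smooth probability density compactly supported in $\square_0$, and let $\beta_n$ be its rescaling to $\square_n$. Define the slope, excess and oscillation by
$$\pi_n(w)=\int\beta_n\nabla w,\quad E_n(w)=2^{-n}\min_c\|w-\pi_n(w)\cdot x-c\|_{\square_n},\quad\omega_n(w)=2^{-n}\|w-(w)_{\square_n}\|_{\square_n}.$$
Then $\omega_n\asymp|\pi_n|+E_n$. Let $d_n(w)$ be the minimum of $\|\nabla(w-w')\|_{\square_n}$ over solutions $w'$ in $\square_n$.

**Lemma 6.** Suppose (4.2) holds on $\square_i$ with $\delta=\delta_i\le1$. (It always holds with $\delta_i=1$.)

(a) For $n\le N$,
$$\omega_n(w)\le C\exp\Big(C\sum_{n<i\le N}\delta_i\Big)\Big(\omega_N(w)+\sum_{n<i\le N}d_i(w)\Big).$$

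(b) Suppose $\pi_{n_0}(w)=0$ and $\omega_N(w)\le W$. Suppose also that $\delta_i\le c$ and $d_i(w)\le W2^{(i-N)/2}$ for $n_0<i\le N$. Then $\omega_n(w)\le CW2^{(n-N)/2}$ for $n_0\le n\le N$.

(c) If $w$ is an entire solution, $\omega_i(w-e\cdot x)\to0$ and $\sum_{i\ge N}\delta_i\le1$, then $\omega_N(w-e\cdot x)\le C|e|\sum_{i\ge N}\delta_i$.

*Proof.* Interior estimates for harmonic functions give, for a fixed large integer $t$,
$$E_{i-t}\le\tfrac12\,2^{-t/2}E_i+C(\delta_i\omega_i+d_i),\qquad|\pi_{i-t}-\pi_i|\le C_1E_i.\tag{4.3}$$
We work along progressions of step $t$; intermediate scales cost a constant.

For (a), each downward step multiplies $|\pi_i|+2C_1E_i$ by at most $1+C\delta_i$ and adds at most $Cd_i$.

For (b), let $\mathcal M=\max2^{(N-n)/2}E_n$. Summing the slope increments from $n_0$ gives $\omega_n\le C\mathcal M2^{(n-N)/2}$. Then (4.3) gives $\mathcal M\le(\frac12+Cc)\mathcal M+CW$.

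For (c), part (a) gives $\omega_i(w)\le C|e|$. Summing (4.3) gives $\sum_{i\ge N}E_i\le C|e|\sum_{i\ge N}\delta_i$, which also bounds $|\pi_N-e|$. ∎

At unit scale we use the following estimate. If $\Delta z+b'\cdot\nabla z=f$ in $\square_1$, then
$$\sup_{\square_0}|\nabla z|\le C(1+\sup_{\square_1}|b'|)^C\big(\omega_1(z)+\|f\|_{L^{2d}(\square_1)}\big).\tag{4.4}$$
It follows from interior $W^{2,2d}$ estimates on balls of radius $c/(1+\sup|b'|)$.

Take $\delta_n$ from Proposition 4(a), with all shells present. Let $\hat\delta_n=\min(\delta_n,1)$ on $\mathcal E_n$, and let $\hat\delta_n=1$ off $\mathcal E_n$ or for small $n$. Put $\mathcal K_m=\exp(C\sum_{n\le m}\hat\delta_n)$.

**Lemma 7 (a priori moments).** For every finite $q$, the norms $\|\mathcal K_m\|_{L^q}$ and $\|F_m\|_{L^q}$ are finite and at most $\exp(m^{1/2+o(1)})$.

*Proof.* The number of failing events $\mathcal E_n$ has a Gaussian tail. Regroup $\sum_{n\le m}X_n/\sqrt n=\sum_i\Upsilon_i$, where $\Upsilon_i$ depends only on $j_i$. By (2.1), its subgaussian norm $s_i$ is at most $i^{-1/2+o(1)}$ for $i\le2m$, and at most $C2^{-i/3}$ for $i>2m$. Independence and $\mathbb Ee^{t\Upsilon_i}\le\exp(Cts_i+Ct^2s_i^2)$ give the bound on $\mathcal K_m$.

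Let $N_0\ge m+h(m)+C$ be the first index from which all the events in Proposition 4(b) hold. Lemmas 5 and 6(c) give $\omega_{N_0}(u_m)\le C$. Thus $\omega_m(u_m)\le C2^{C(N_0-m)}$, whose $L^q$ norm is at most $C2^{Ch(m)}$. Lemma 6(a) gives $\omega_1(u_m)\le C\mathcal K_m\omega_m(u_m)$. Conclude by (4.4). ∎

## 5. Adding one shell

Fix $\alpha\in(0,\frac12)$ and let $m$ be large. Abbreviate
$$a=a_m,\quad u=u_m,\quad\lambda=\lambda_m,\quad h=h(m),\quad\delta=m^{-\alpha},\quad n_0=\lfloor m/(2d+6)\rfloor.$$
Let $j,\psi,\Gamma$ denote the fields of shell $m+1$, and put $Y=Y_{m+1,m+3h}$. Let $u^\pm$ be the harmonic coordinates for $a\pm j$, so that $u^+=u_{m+1}$.

Let $\mathcal G=\mathcal G_m$ be the event that:

- for $n_0\le n\le m$, the event $\mathcal E_n$ holds and $\delta_n\le\delta$, where $\delta_n$ includes the shells up to $m+1$;
- the events of Proposition 4(b) hold for $a$ and $a\pm j$ at all $N\ge m+2h$.

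This event belongs to $\mathcal F_{m+1}$ and is invariant under $j\to-j$. Since $X_n$ has subgaussian norm $O(h^{3/2})$,
$$\mathbb P[\mathcal G^c]\le\exp(-m^{1-2\alpha-o(1)}).\tag{5.1}$$
In Sections 5.1–5.3 we work on $\mathcal G$. There $Y\le\text{poly}$, and Lemma 6(c) shows that $\omega_{m+2h}(u-x)$ and $\omega_{m+2h}(u^\pm-x)$ are negligible.

### 5.1. A uniform estimate

Take the averaging scale $r=2^{m-2h}$. Put $\rho=2^{m-h}$, $R=2^{m+2h}$, $\square=\square_{m+2h}$ and $\pi=\pi_{m-h}$. Define
$$[f]_s=\sup_{x\in s\square}\|f\|_{x+\square_{m-h}} .$$
Call $w$ *admissible* on $s'\square$, where $s'\le\frac12$, if two conditions hold. First, $[\nabla w]_{s'}\le2^{Cm}$. Second, on each cube $Q$ of side $4\rho$ centered in $s'\square$, there is a solution $w'$ with $\|\nabla(w-w')\|_Q\le\mathfrak n$. In this subsection the coefficient field may be any field of Proposition 4(a) with $n=m$ and $\delta_m\le\delta$.

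Write $s_1=s+m^{-3}\le s'$. By (4.1), an admissible $w$ satisfies
$$[\mathcal Cw]_s\le C\delta[Sw]_{s_1}+\mathfrak n,\qquad[Sw]_s\le C[\nabla\bar w]_{s_1}+C\delta[Sw]_{s_1}+\mathfrak n.\tag{5.2}$$
Next, if $-\Delta v=\operatorname{div}f$ in $s_1\square$, then
$$[\nabla v]_s\le Ch[f]_{s_1}+\text{poly}\cdot R^{-1}\|v-(v)_{\square/2}\|_{\square/2}.\tag{5.3}$$
To see this, fix $x\in s\square$ and restrict $f$ to the cube of side $R/m^3$ centered at $x$. Solve the equation with this source on $\mathbb R^d$. The energy estimate controls the contribution from within distance $C\rho$ of $x$. The kernel bound $C|y|^{-d}$ controls each of the remaining $O(h)$ dyadic annuli. What is left of $v$ is harmonic in that cube, and the interior gradient estimate applies to it.

**Lemma 8.** Let $w$ be admissible on $s'\square$, with $\omega_{m+2h}(w-e\cdot x)\le\mathfrak n$ and $-\Delta\bar w=\operatorname{div}(\mathcal Cw+f)$. For fixed $s<s'$,
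$$[Sw]_s\le C(|e|+h[f]_{s'})+\mathfrak n,\qquad[\nabla\bar w-e]_s\le Ch(\delta|e|+[f]_{s'})+\mathfrak n .$$

*Proof.* Combine (5.2) with (5.3) for $\bar w-e\cdot x$:
$$[Sw]_s\le C(|e|+h[f]_{s'})+Ch\delta[Sw]_{s+3m^{-3}}+\mathfrak n .$$
Since $h\delta\to0$, iterating $m^2$ times eliminates the initial bound $2^{Cm}$. This proves the first claim. Apply (5.2) and (5.3) once more for the second. ∎

### 5.2. Expansion to second order

We apply Lemma 8 finitely many times, decreasing $s$ each time while keeping $s\ge\frac14$. We omit this subscript. Applied to $u$ and $u^\pm$, each with its own coefficient field, it gives
$$[Su]+[Su^\pm]\le C,\qquad[\nabla\bar u-I]+[\nabla\bar u^\pm-I]\le Ch\delta.\tag{5.4}$$
Averaging at scale $r$ changes the slopes and oscillations of these functions negligibly at scales between $\rho$ and $2^{m+1}$. Therefore
$$|\pi(u)-I|+\omega_{m-h}(u-x)\le Ch\delta,\qquad\omega_{m+1}(u)+\omega_{m+1}(u^\pm)\le C.\tag{5.5}$$

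Split $u^+-u$ into its odd and even parts in $j$:
$$w_1=\tfrac12(u^+-u^-),\qquad w_2=\tfrac12(u^++u^-)-u .$$
The oscillation of $j$ on cubes of side $4\rho$ is negligible. By (5.4) and the energy estimate, both $w_1$ and $w_2$ are admissible for $a$. They satisfy $-\Delta\bar w_i=\operatorname{div}(\mathcal Cw_i+f_i)$, where
$$f_1=\tfrac1{2\lambda}\overline{j\nabla(u^++u^-)},\qquad f_2=\tfrac1\lambda\overline{j\nabla w_1}.$$
Taking $j$ outside these averages costs a negligible error.

By (5.4), $[f_1-j/\lambda]\le Ch\delta Y/\lambda$. Lemma 8 and (5.2) give $[\mathcal Cw_1]\le Ch\delta Y/\lambda$. Now $-\Delta\psi=\operatorname{div}j$, and $|\psi|/R$ is negligible on $\square$. Applying (5.3) to $\bar w_1-\psi/\lambda$ gives
$$[\nabla\bar w_1-\Gamma/\lambda]+|\pi(w_1)-\Gamma(0)/\lambda|\le Ch^2\delta Y/\lambda.\tag{5.6}$$
Insert this into $f_2$, and apply Lemma 8 and (5.2) to $w_2$. We obtain
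$$[f_2-j\Gamma/\lambda^2]+[\mathcal Cw_2]\le Ch^2\delta Y^2/\lambda^2 .$$

Let $K=\nabla(\eta\,\Delta^{-1}\nabla\beta_{m-h})$, where the cutoff $\eta$ is supported in $\square/4$ and equals $1$ on $\square/8$. Then $\int K=0$ and $|K|\le C(\rho+|x|)^{-d}$. Integration by parts gives
$$\pi(w_2)=\int K^T\nabla\bar w_2+\mathfrak n=-\int K^T(\mathcal Cw_2+f_2)+\mathfrak n,$$
because the terms containing derivatives of $\eta$ are $O(\omega_{m+2h}(w_2))$. Consequently
$$\pi(w_2)=\lambda^{-2}\mathcal W+O(h^3\delta Y^2/\lambda^2),\qquad\mathcal W:=-\int K^Tj\Gamma.\tag{5.7}$$
The matrix $\mathcal W$ depends only on $j$, and $|\mathcal W|\le ChY^2$. It has mean zero, since $\mathbb E\,j\Gamma$ is constant and $\int K=0$. This cancellation makes the drift error summable.

### 5.3. Passing to the origin

**Lemma 9.** Let $w$ be a row vector of functions with $\omega_m(w)\le W$. Suppose $d_i(w)\le W2^{(i-m)/2}$ for $n_0<i\le m$, where $d_i$ refers to $a$. Then there is a matrix $U$ with $|U|\le CW$ such that
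$$U=\pi(u)^{-1}\pi(w)+O(W2^{-h/2}),\qquad\omega_n(w-uU)\le CW2^{(n-m)/4}\quad(0\le n\le m).$$

*Proof.* If $\pi_{n_0}(ue)=0$, Lemma 6(b) gives $|\pi(ue)|\le C2^{-h/2}|e|$. By (5.5), this forces $e=0$. So we can choose $U$ such that $z=w-uU$ has $\pi_{n_0}(z)=0$.

Lemma 6(b) gives $\omega_n(z)\le C(W+|U|)2^{(n-m)/2}$ for $n_0\le n\le m$. Lemma 6(a) gives $|\pi(w)|\le CW$, since $h\delta\le1$. Taking $n=m-h$ proves the claims about $U$. For $n<n_0$, use
$$\omega_n(z)\le2^{(d/2+1)n_0}\omega_{n_0}(z)\le CW2^{-m/4}.\qquad∎$$

The lemma applies to $u^+$ with $W=\text{poly}$. Indeed, Lemma 6(a) gives $\omega_{i+1}(u^+)\le C2^{(m-i)/4}$ for $n_0\le i\le m$. The energy and Caccioppoli estimates then give
$$d_i(u^+)\le\sup_{\square_i}|j-j(0)|\,\|\nabla u^+\|_{\square_i}\le\text{poly}\cdot2^{3(i-m)/4}.$$
Call the resulting matrix $U_{m+1}$. On $\mathcal G$,
$$\omega_n(u_{m+1}-u_mU_{m+1})\le\text{poly}\cdot2^{(n-m)/4}\qquad(0\le n\le m).\tag{5.8}$$

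### 5.4. The recursion

Define
$$D=\mathbf 1_{\mathcal G}\big(\pi(u)^{-1}\pi(w_1)-\Gamma(0)/\lambda\big)+\mathcal W/\lambda^2 .$$
Off $\mathcal G$, set $U_{m+1}=I+\Gamma(0)/\lambda+D$. The first term of $D$ is odd in $j$. By (5.5)–(5.7), on the whole probability space,
$$\begin{gathered}U_{m+1}=I+\Gamma_{m+1}(0)/\lambda_m+D+D',\qquad\mathbb E[D|\mathcal F_m]=0,\\|D|\le Ch^2Y^2m^{-1/2-\alpha},\qquad|D'|\le Ch^3Y^2m^{-1-\alpha}.\end{gathered}\tag{5.9}$$
Here $U_{m+1}$ is $\mathcal F_{m+1}$-measurable and $Y$ is independent of $\mathcal F_m$.

**Lemma 10.** Let $\nabla w$ and $f=\operatorname{div}(a\nabla w)$ be stationary. Suppose Lemma 9 applies on an event $\mathcal G_0\subset\mathcal G$, and that $\|W\|_{L^q}\le\text{poly}$ and $\|f\|_{L^q}\le C2^{-m/2}$ for all $q$. Put $z=\mathbf 1_{\mathcal G_0}(w-uU)$. Then $\sup_{\square_0}|\nabla z|$ is negligible in every $L^q$.

If all moments of $\nabla w$ and $\nabla u$ are also polynomially bounded, then $\ell_x(z)$ is negligible in every $L^q$, uniformly in $0<|x|\le2^{m-g(m)}$.

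*Proof.* The first claim follows from Lemma 9 and (4.4). It also covers $\ell_x(z)$ for $|x|<\frac12$.

For larger $|x|$, replace the values at $0$ and $x$ by averages over cubes of side $s=|x|2^{-g/(8d)}$. By stationarity of the gradients, this changes $\ell_x(z)$ by at most $\text{poly}\cdot s/|x|$ in $L^q$. Choose $n$ with $2^n\asymp|x|$ so that $\square_n$ contains both cubes. The difference of the averages, divided by $|x|$, is at most $C(|x|/s)^{d/2}\omega_n(z)\le CW2^{g/16-g/4}$. ∎

For $w=u^+$ we have $f=-(\operatorname{div}j)\cdot\nabla u^+$. Lemma 7 verifies the required bound on $f$.

## 6. The harmonic coordinates

### Proof of Theorem 1

Fix $\alpha'\in(0,\alpha)$. For a unit vector $y$ and $q>0$,
$$|y+z|^q=1+q\,y\cdot z+\tfrac q2|z|^2+\tfrac{q(q-2)}2(y\cdot z)^2+O(|z|^3+|z|^{q+3}).$$
Since $\frac q2+\frac{q(q-2)}{2(d+2)}=\zeta(q)$, equations (5.9) and (2.2) give, for any $\mathcal F_m$-measurable unit row vector $y$,
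$$\mathbb E\big[|yU_{m+1}|^q\,\big|\,\mathcal F_m\big]=1+\zeta(q)\gamma\lambda_m^{-2}+O(m^{-1-\alpha'}).\tag{6.1}$$

First take $\alpha=\frac15$. For every $q$,
$$\|F_{m+1}(0)-F_m(0)U_{m+1}\|_{L^q}\le\mathfrak n.\tag{6.2}$$
On $\mathcal G$ this is Lemma 10. Off $\mathcal G$ use Hölder's inequality: the probability $\exp(-m^{3/5-o(1)})$ beats the moments in Lemma 7.

By (6.1), (6.2) and Lemma 1, all moments of $F_m$ are polynomially bounded. With this improvement, (5.1) gives (6.2) for every $\alpha<\frac12$.

Fix a unit row vector $y$ and let $\varphi_m=\mathbb E|yF_m|^q$. Since $\mathbb E\,yF_m=y$, Hölder's inequality gives $\varphi_m\ge1/\text{poly}$, even for $q<1$. The negligible additive error can therefore be absorbed:
$$\varphi_{m+1}=\varphi_m\big(1+\zeta(q)\gamma\lambda_m^{-2}+O(m^{-1-\alpha'})\big).\tag{6.3}$$
For $q=2$, isotropy gives $\varphi_m=\lambda_m$, and $\zeta(2)=1$. Hence $\lambda_{m+1}^2-\lambda_m^2=2\gamma+O(m^{-\alpha'})$, and
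$$\lambda_m^2=2\gamma m+O(m^{1-\alpha'})=\tilde\lambda_{2^m}^2\big(1+O(m^{-\alpha'})\big).\tag{6.4}$$
Inserting this in (6.3) gives $\varphi_m\asymp m^{\zeta(q)/2}$, the first assertion.

Expand the determinant of (5.9). Since $\operatorname{tr}\Gamma=0$ and $\mathbb E\operatorname{tr}\Gamma^2=0$, we get, for $q\ge2$,
$$\mathbb E\big[|\det U_{m+1}|^q\,\big|\,\mathcal F_m\big]=1+O(m^{-1-\alpha'}).$$
By (6.2), all moments of $\det F_m$ are bounded. The determinant is a null Lagrangian, so $\mathbb E\det F_m=1$. Hölder's inequality gives the lower bounds. ∎

### Increments

The same argument shows that, for $0<|x|\le2^{m-g(m)}$,
$$\mathbb E|\ell_x(u_m)|^q\asymp(\tilde\lambda_{2^m}/\tilde\lambda_{|x|})^{\zeta(q)}.\tag{6.5}$$
Let $m_0$ be the least $m\ge C$ with $|x|\le2^{m-g(m)}$. Then $m_0\asymp\tilde\lambda_{|x|}^2$. By the second part of Lemma 10, (6.2) holds for $\ell_x(u_m)$ when $m\ge m_0$, and hence so does (6.3). Since $\mathbb E\ell_x(u_m)=x/|x|$, it remains to bound every moment of $\ell_x(u_{m_0})$ by a constant.

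For bounded $m_0$, use $\|\ell_x(u_m)\|_{L^q}\le\|F_m\|_{L^q}$. This inequality also handles $\mathcal G_{m_0}^c$. For large $m_0$, the ratio $\rho/|x|$ is negligible. Averaging $\bar u$ over cubes of side $\rho$ therefore changes $\ell_x(u)$ negligibly in $L^q$. On $\mathcal G_{m_0}$, the averaged function has bounded gradient by (5.4). This proves (6.5).

### Proof of Theorem 2

In the time $\tau=\ln\tilde\lambda_L$, the process $G$ is the derivative flow of an isotropic Brownian flow. By (2.2), its driving noise has diagonal variance $\sigma_1=\frac1{d+2}$ and off-diagonal variance $\sigma_2=\frac{d+1}{(d-1)(d+2)}$. The Lyapunov exponents of such a flow are $\frac12((d-i)\sigma_2-i\sigma_1)$ [LJ, BH], which here equal $2\chi_i$. Thus $G_m$ has singular values $m^{\chi_i+o(1)}$, and
$$|G_m||G_m^{-1}|=m^{2\chi_1+o(1)},\qquad2\chi_1=\frac d{2(d+2)}<\frac12 .$$
Choose $2\chi_1<\alpha'<\alpha<\frac12$.

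*Step 1: comparison of the products.* The matrix $V_{m+1}=G_m^{-1}G_{m+1}$ depends only on $j_{m+1}$. By its Itô equation and (6.4), the matrix $V_{m+1}-I-\Gamma_{m+1}(0)/\lambda_m$ is centered and is $O(m^{-1/2-\alpha'})$ in every $L^q$. Also $V_{m+1}^{-1}-I=O(m^{-1/2})$ in every $L^q$. By (5.9), $B_{m+1}=U_{m+1}V_{m+1}^{-1}-I$ satisfies
$$|\mathbb E[B_{m+1}|\mathcal F_m]|\le Cm^{-1-\alpha'},\qquad\mathbb E[|B_{m+1}|^2|\mathcal F_m]\le Cm^{-1-2\alpha'}.$$

Fix $m_1$, and put $\Pi_m=U_{m_1+1}\cdots U_m$ and $Z_m=\Pi_mG_m^{-1}$. Then
$$Z_{m+1}=Z_m(I+G_mB_{m+1}G_m^{-1}).$$
Because $\alpha'>2\chi_1$, the conditional means and conditional second moments of $G_mB_{m+1}G_m^{-1}$ are almost surely absolutely summable. Hence $|Z_m|^2$, divided by a convergent predictable product, is a nonnegative supermartingale. So $Z_m$ is almost surely bounded. Its increments then have summable conditional means and variances, and $Z_m$ converges to a limit $Z_\infty$.

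Likewise $\sum\operatorname{tr}B_m$ and $\sum|B_m|^2$ converge, and $\det U_m=\det(I+B_m)$. These facts hold for all $m_1$ simultaneously. We may therefore choose a large random $m_1$ for which $Z_\infty$ is invertible.

*Step 2: convergence.* By Borel–Cantelli, $\mathcal G_m$ holds for all large $m$. We have
$$u_{m+1}\Pi_{m+1}^{-1}-u_m\Pi_m^{-1}=(u_{m+1}-u_mU_{m+1})\Pi_{m+1}^{-1},$$
and $\Pi_m^{\pm1}$ grow at most polynomially. By (5.8), $u_m\Pi_m^{-1}$ converges modulo constants in $L^2_{\rm loc}$. By elliptic regularity it converges in $C^1_{\rm loc}$. The limit $v$ solves $\Delta v+b\cdot\nabla v=0$. Thus
$$F_m(0)G_m^{-1}\to Z:=\nabla v(0)Z_\infty .$$

*Step 3: invertibility.* The field
$$\mathcal J(x)=\lim_m\det F_m(x)=\det\nabla v(x)\,\det Z_\infty$$
is stationary. By the uniform integrability given by Theorem 1, $\mathbb E\mathcal J=1$. Ergodicity implies $\mathcal J\not\equiv0$ almost surely.

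The band-limited field $b$ is real analytic, so $v$ and $\mathcal J$ are too. The zero set of $\mathcal J$ therefore has Lebesgue measure zero. By stationarity, $\det Z=\mathcal J(0)\ne0$ almost surely.

The singular values of $F_m(0)$ and $G_m$ are now comparable. For fixed unit $y$, Itô's formula shows that $\ln|yG_L|$ is Gaussian with mean $\frac{d\tau}{2(d+2)}$ and variance $\frac\tau{d+2}$. For an independent uniform $y$, the difference $\ln|G_L|-\ln|yG_L|$ is tight. This gives the central limit theorem. ∎

### Proof of Theorem 4

Every large $n$ has the form $m-h(m)$. Summing (5.8) shows that $\omega_n(v-u_m\Pi_m^{-1})$ almost surely decays faster than any power of $m$. By (5.5), uniformly in $e\in\mathbb R^d$,
$$\omega_n(ve)\asymp|\pi_n(ve)|\asymp|\Pi_m^{-1}e|.\tag{6.6}$$
Since $-\chi_i=\chi_{d+1-i}$, the singular values of $\Pi_m^{-1}$ are $m^{\chi_i+o(1)}$.

By (6.1) with $q=2$ and the supermartingale maximal inequality,
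$$\mathbb P\Big[\max_{2^l<m\le2^{l+1}}|U_{2^l+1}\cdots U_m|>l\Big]\le Cl^{-2}.$$
The determinants of these products tend to $1$. So the products and their inverses are almost surely $e^{o(l)}$.

We use the deterministic form of Oseledets' theorem [Ru, Proposition 1.3]. If $|T_l|\le e^{o(l)}$ and the singular values of $T_l\cdots T_1$ have exponential growth rates, then some basis of vectors realizes these rates. Apply this to $\Pi_{2^l}^{-1}$. We obtain a basis $(e^i)$ with $|\Pi_m^{-1}e^i|=m^{\chi_i+o(1)}$. By (6.6), the functions $v^i=ve^i$ have the stated growth.

Finally, let $z$ be an entire solution with $\omega_N(z)=O(2^{N/4})$. Almost surely $\hat\delta_i\to0$. For large $n$, (6.6) lets us choose $e$ with $\pi_n(z-ve)=0$. Letting $N\to\infty$ in Lemma 6(b) shows that $z-ve$ is constant on $\square_n$. By analyticity it is constant everywhere. ∎

## 7. The Lagrangian coordinates

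We prove Theorem 3 by comparing $\mathbf u_T$ with $u_m$, where $m=\lfloor\log_2\sqrt T\rfloor$. Use the notation of Section 5 with $\alpha=\frac15$, and put $a_\infty=a_m+\sum_{i>m}(j_i-j_i(0))$. Define $\mathcal G_0\subset\mathcal G$ by including all shells in $\delta_n$. It still satisfies (5.1).

*Step 1: a crude displacement bound.* The field $\phi(t,x)=\mathbf u(t,x)-x$ is stationary. We claim that
$$\|\phi(t)\|_{L^q}\le C2^m\sqrt m\qquad(0\le t\le T).$$
The environment seen from $X_t$ is stationary, and its time reversal has drift $-b$. Apply Itô's formula forward and backward to $\sum_{i\le m}\psi_i$. This writes $2\int_0^tb_m(X_s)\,ds$ as the sum of a forward and a backward martingale. By Burkholder's inequality, each has $L^q$ norm at most $C\sqrt{tm}$. The remaining drift $b-b_m$ contributes at most $Ct2^{-m}$. This proves the claim.

Let $\vartheta(s)=T^{-1}\theta(1-s/T)$. For $0\le t\le T$, define
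$$w(t)=\int_0^t\vartheta(t-s)\mathbf u(s)\,ds=c(t)x+\Psi(t),\qquad c(t)=\int_0^t\vartheta .$$
Then $w(T)=\mathbf u_T$, $c(T)=1$, $\Psi(0)=0$, and
$$\operatorname{div}(a_\infty\nabla w)=\partial_t\Psi,\qquad|\Psi|+T|\partial_t\Psi|\le C2^mH.\tag{7.1}$$
Here $H=2^{-m}T^{-1}\int_0^T|\phi(s)|\,ds$ is stationary, and $\|H\|_{L^q}\le C\sqrt m$.

*Step 2: comparison near the origin.* Put $W_0=1+\max_{0\le i\le m+1}\|H\|_{\square_i}$, which has polynomially bounded moments. By (7.1), $\omega_{m+1}(\mathbf u_T)\le CW_0$. Relative to $a_\infty$, we also have $d_i(\mathbf u_T)\le C2^{i-m}W_0$. Lemma 6(a), Lemma 7 and (4.4) give
$$\|\nabla\mathbf u_T\|_{L^q}\le\exp(m^{1/2+o(1)}).$$

On $\mathcal G_0$, Lemma 6(a) gives $\omega_i(\mathbf u_T)\le CW_02^{(m-i)/4}$ for $n_0\le i\le m+1$. Moreover $|a_\infty-a_m|\le\text{poly}\cdot2^{i-m}$ on $\square_i$. As for $u^+$, the energy and Caccioppoli estimates show that Lemma 9 applies to $\mathbf u_T$, with $W=\text{poly}\cdot W_0$. The source
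$$\operatorname{div}(a_m\nabla\mathbf u_T)=\partial_t\Psi(T)-(b-b_m)\cdot\nabla\mathbf u_T$$
satisfies the hypothesis of Lemma 10.

The first part of that lemma, together with (5.1), shows that $\nabla\mathbf u_T$ has polynomially bounded moments. The second part then gives
$$\big\|\mathbf 1_{\mathcal G_0}\big(\ell_x(\mathbf u_T)-\ell_x(u_m)U\big)\big\|_{L^q}\le\mathfrak n,\qquad U=\pi(u_m)^{-1}\pi(\mathbf u_T)+O(W2^{-h/2}).\tag{7.2}$$

*Step 3: $U$ is close to $I$.* Let $\mathcal G_1=\mathcal G_0\cap\{[H]_1+W_0\le2^{h/4}\}$. Its complement has negligible probability, by Markov's inequality with exponent $16d$ and a union bound over $C2^{3dh}$ cubes.

On $\mathcal G_1$, (7.1) shows that each $w(t)$ is admissible for $a_\infty$ on $\square/2$. Also
$$\partial_t\bar\Psi-\lambda\Delta\bar\Psi=\lambda\operatorname{div}\mathcal Cw .$$
Include a supremum over $t\le T$ in the norms $[\,\cdot\,]_s$. In place of (5.3) we have
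$$[\nabla\bar\Psi]_s\le Ch[\mathcal Cw]_{s_1}+\mathfrak n\,(1+[Sw]_{s_1}).\tag{7.3}$$

To prove this, apply Duhamel's formula to $\eta\bar\Psi$, where $\eta$ equals $1$ on $(s+m^{-3}/3)\square$ and is supported in $(s+m^{-3}/2)\square$. The terms containing derivatives of $\eta$ are supported at distance at least $R/\text{poly}$ from $s\square$. Since $\sqrt{\lambda T}\le\text{poly}\cdot2^{-2h}R$, they contribute at most $2^{Cm}\exp(-2^h)$, which is negligible. The main term is
$$\int_0^{\lambda t}\nabla e^{\sigma\Delta}\operatorname{div}(\eta\,\mathcal Cw)(t-\sigma/\lambda)\,d\sigma .$$
Its integrand has norm at most $C\sigma^{-1}[\mathcal Cw]_{s_1}$. Because $\mathcal Cw$ is an average at scale $r$, it also has norm at most $\text{poly}\cdot\sigma^{-1/2}r^{-1}[Sw]_{s_1}$. Splitting the integral at $\sigma=r^24^{-h}$ proves (7.3).

The iteration in Lemma 8, with (7.3) in place of (5.3), gives $[Sw]_{1/4}\le C$ and $[\nabla\bar\Psi]_{1/4}\le Ch\delta$. Hence $U=I+O(h\delta)$ on $\mathcal G_1$.

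*Step 4: conclusion.* Off $\mathcal G_1$, both $\ell_x(\mathbf u_T)$ and $\ell_x(u_m)$ contribute negligibly to every moment, because their moments are polynomially bounded. Thus (7.2) and (6.5) prove (1.2).

By Cauchy–Schwarz,
$$|\ell_x(\mathbf u_T)|^2\le\frac CT\int_0^T|\ell_x(\mathbf u(t))|^2dt .$$
So (1.2) with $q=2p$ gives (1.1) for large $T$ and $|x|\le T^{1/4}$. In the remaining cases, $\tilde\lambda_{\sqrt T}/\tilde\lambda_{|x|}$ is bounded. There (1.1) follows from Jensen's inequality and $\mathbb E\ell_x(\mathbf u(t))=x/|x|$. ∎
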